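\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}

\title{A Sharp Spectral Criterion for Inviscid Damping of Monotone Shear Flows for 2D Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

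\begin{abstract}
We consider the compressible Euler equations on $\mathbb T\times\R$, linearized at a shear flow $(U(y),0)$ whose shear rate is bounded above and away from zero. No smallness is imposed on $U''$ or on the Mach number $M$. We prove that each of the Couette rates, $t^{1/2}$ for the acoustic variables and $t^{-1/2}$, $t^{-3/2}$ for the solenoidal velocity, holds if and only if neither $U$ nor any limit of its translates has an unstable or neutral radiating mode. The regularity required for damping is optimal in a natural scale, and all the rates are attained by an open dense set of data. The spectral condition holds for every such profile when $M$ is large, with a threshold of optimal order. It holds for every Rayleigh-stable profile when $M$ is small, and for each $M$ it fails for some profile.
\end{abstract}

\section{Introduction}

An inviscid isentropic gas on $\mathbb T\times\R$ with Mach number $M>0$ obeys
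\[
\partial_t\widetilde\rho+\nabla\cdot(\widetilde\rho\,\widetilde u)=0,\qquad
\partial_t(\widetilde\rho\,\widetilde u)+\nabla\cdot(\widetilde\rho\,\widetilde u\otimes\widetilde u)+M^{-2}\nabla\widetilde p(\widetilde\rho)=0 .
\]
Normalize the pressure by $\widetilde p\,'(1)=1$. Linearizing at the steady state $\widetilde\rho=1$, $\widetilde u=(U(y),0)$ gives
\begin{equation}\label{lin}
\begin{cases}
\partial_t\rho+U\partial_x\rho+\nabla\cdot v=0,\\
\partial_tv+U\partial_xv+(U'v_2,0)+M^{-2}\nabla\rho=0.
\end{cases}
\end{equation}
We write $\alpha=\nabla\cdot v$, $\omega=\partial_xv_2-\partial_yv_1$, $v_{\rm irr}=\nabla\Delta^{-1}\alpha$ and $v_{\rm sol}=\nabla^\perp\Delta^{-1}\omega$. All solutions have zero average in $x$.

For incompressible fluids, linear inviscid damping of monotone flows was first proved under a smallness condition, by Zillinger \cite{Z}. Wei--Zhang--Zhao \cite{WZZ,WZZ2} replaced smallness by a spectral assumption on the Rayleigh operator. Other proofs are due to Jia \cite{J} and Grenier--Nguyen--Rousset--Soffer \cite{GNRS}.

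For compressible fluids, much of the literature concerns normal modes. We mention the vortex sheet analysis of Miles \cite{Mi}, the shear layer instabilities of Blumen--Drazin--Billings \cite{BDB}, and the recent rigorous construction of long-wave unstable modes for bounded monotone layers by Wang--Wang--Wu--Zhang \cite{WWWZ}. The initial value problem for Couette flow was solved by Antonelli--Dolce--Marcati \cite{ADM}, who confirmed the generic $t^{1/2}$ growth predicted in the physics literature \cite{CRS}. Their preprint \cite{ADM0} considers flows near Couette, with a loss in the rates.

The closest work to ours, and the strongest we know of, is that of Li--Zhang--Zhao \cite{LZZ}. They assume
\begin{equation}\label{H}
0<U'_{\inf}\le U'\le U'_{\sup}<\infty,\qquad U''\in W^{n,\infty}(\R),
\end{equation}
with $n$ a large fixed integer, and in addition $\|U''\|_{W^{n,\infty}}\le\epsilon(U'_{\inf},U'_{\sup},M)$. They prove
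\begin{equation}\label{LZZ}
\tfrac1M\|\rho\|_{L^2}+\|v_{\rm irr}\|_{L^2}\lesssim\mathcal N_{in}\jp t^{\frac12},\quad
\|(v_{\rm sol})_1\|_{L^2}\lesssim\mathcal N_{in}\jp t^{-\frac12},\quad
\|(v_{\rm sol})_2\|_{L^2}\lesssim\mathcal N_{in}\jp t^{-\frac32},
\end{equation}
where $\mathcal N_{in}\approx M^{-1}\|\rho_{in}\|_{L^2_xH^5_y}+\|(\alpha_{in},\omega_{in})\|_{H^{-1}_xH^4_y}$.

This leaves open which profiles in the class \eqref{H} satisfy \eqref{LZZ}, how much regularity is needed, and whether the rates are attained away from Couette flow. We answer these three questions.

\subsection{Main result}

Let $k\ge1$ be an integer and $\im c\ge0$. The density of a solution of \eqref{lin} proportional to $e^{ik(x-ct)}$ satisfies the Pridmore-Brown equation \cite{PB}
\begin{equation}\label{PB}
\rho''-\frac{2U'}{U-c}\rho'-k^2\big(1-M^2(U-c)^2\big)\rho=0 .
\end{equation}
For real $c$ we admit only the solutions that are locally uniform limits of solutions for $c+i\gamma$, as $\gamma\downarrow0$. They form a two-dimensional space (Lemma \ref{crit}). A \emph{mode} is a nonzero solution satisfying the radiation condition
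\begin{equation}\label{rad}
\rho'\pm ikM(U-c)\rho=o(|y|^{3/2})\qquad\text{as }y\to\pm\infty .
\end{equation}
It is \emph{neutral} if $c\in\R$ and \emph{unstable} if $\im c>0$. Unstable modes are exponentially decaying eigenfunctions.

Since $U''$ need not decay, the behavior of $U$ at infinity also matters. Let $\cH(U)$ be the closure of $\{U(\cdot+y_0)-U(y_0):y_0\in\R\}$ under locally uniform convergence. It is compact in $C^{n+1}_{\rm loc}$, and its elements obey the same bounds as $U$. The spectral condition is
\begin{equation}\tag{S}\label{S}
\text{no profile in $\cH(U)$ has a mode, for any $k\ge1$.}
\end{equation}
If $U''\to0$ at infinity, then $\cH(U)$ consists of translates of $U$ and Couette flows. Couette flows have no modes (Lemma \ref{couette}), so in that case \eqref{S} says only that $U$ has no mode.

Let $q=\omega+U'\rho$, let $f_k$ denote the $k$-th Fourier coefficient in $x$, and put $\|f\|_{\widetilde H^s}=\|\jp{\partial_y/k}^sf\|_{L^2_y}$. We measure solutions by
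\[
\|(\rho,v)\|_{\cX^s}^2=\sum_{k\ne0}\Big(\|(\rho_k/M,v_k)\|^2_{\widetilde H^{s-1/2}}+k^{-2}\|q_k\|^2_{\widetilde H^s}\Big).
\]

\begin{theorem}\label{main}
Let $M>0$ and let $U$ satisfy \eqref{H}.
\begin{enumerate}
\item[(i)] If \eqref{S} holds, then for all $t\ge0$ and $0\le s\le2$,
\begin{align}
\|(\rho,v)(t)\|_{\cX^{-s}}&\lesssim\jp t^{-s}\|(\rho_{in},v_{in})\|_{\cX^s},\label{e0}\\
\|(\rho/M,v)(t)\|_{L^2}&\lesssim\|(\rho_{in}/M,v_{in})\|_{L^2}+t^{1/2}\|(\rho_{in},v_{in})\|_{\cX^0},\label{e1}\\
\|(v_{\rm sol})_1(t)\|_{L^2}&\lesssim\jp t^{-1/2}\|(\rho_{in},v_{in})\|_{\cX^{1/2}},\label{e2}\\
\|(v_{\rm sol})_2(t)\|_{L^2}&\lesssim\jp t^{-3/2}\|(\rho_{in},v_{in})\|_{\cX^{3/2}}.\label{e3}
\end{align}
The indices of $\cX^{1/2}$ and $\cX^{3/2}$ cannot be lowered.
\item[(ii)] If any one of the three bounds \eqref{LZZ} holds for all data, then \eqref{S} holds.
\item[(iii)] Suppose only that no profile in $\cH(U)$ has a neutral mode. Then there is $\delta>0$ such that \eqref{e0}--\eqref{e3} hold for every solution with $\|(\rho,v)(t)\|_{L^2}=O(e^{\delta t})$.
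\end{enumerate}
\end{theorem}

All the data norms in \eqref{e1}--\eqref{e3} are bounded by a multiple of
\[
\|\rho_{in}\|_{L^2_xH^{3/2}_y}+\|\alpha_{in}\|_{H^{-1}_xL^2_y}+\|\omega_{in}\|_{H^{-1}_xH^{3/2}_y}\lesssim\mathcal N_{in}.
\]
Thus each bound in \eqref{LZZ} is equivalent to \eqref{S}. The rates are sharp for every stable profile.

\begin{theorem}\label{sharp}
Assume \eqref{H} and \eqref{S}. There is a closed subspace $\mathcal Y\subset\cX^{3/2}$ of infinite codimension such that, for data in $\cX^{3/2}\setminus\mathcal Y$ and large $t$,
\[
\|\rho\|_{L^2}\approx\|v_{\rm irr}\|_{L^2}\approx t^{1/2},\qquad
\|(v_{\rm sol})_1\|_{L^2}\approx t^{-1/2},\qquad\|(v_{\rm sol})_2\|_{L^2}\approx t^{-3/2},
\]
with constants depending on the data.
\end{theorem}

The last theorem verifies \eqref{S} in several regimes and shows that it can fail.

\begin{theorem}\label{criteria}
\begin{enumerate}
\item[(a)] There is $\epsilon_0=\epsilon_0(U'_{\inf},U'_{\sup})>0$ such that \eqref{S} holds whenever $U$ satisfies \eqref{H} and
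\[
\|U''\|_{L^\infty}\le\epsilon_0(1+M)^{1/2},\qquad\|U'''\|_{L^\infty}\le\epsilon_0(1+M).
\]
In particular, every profile in the class \eqref{H} satisfies \eqref{S} for all large $M$.
\item[(b)] Let $U$ satisfy \eqref{H}. Suppose that for all $V\in\cH(U)$, $k\ge1$ and $\im c\ge0$, Rayleigh's equation $\psi''-k^2\psi=V''\psi/(V-c-i0)$ has no nonzero solution in $L^2(\R)$. Then \eqref{S} holds for all small $M$.
\item[(c)] For each $M>0$, some profile in the class \eqref{H} has an unstable mode. Moreover, there is a profile $V$ in this class such that $U(y)=M^{-1/2}V(M^{1/2}y)$ has an unstable mode for all large $M$. Hence the powers of $M$ in (a) are optimal.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof of Theorem \ref{main}(i) uses only the bounds \eqref{H} and the compactness and translation invariance of $\cH(U)$. So under the hypothesis of (a), the constants depend only on $U'_{\inf}$, $U'_{\sup}$, $\|U''\|_{W^{n,\infty}}$ and $M$, and the theorem of \cite{LZZ} is a special case. We do not claim constants uniform in $M$. We also do not describe the long-time behavior when neutral modes are present.
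\end{remark}

\subsection{Strategy of the proof}

\subsubsection{A normal form}
We conjugate each Fourier mode of \eqref{lin} to a unitary flow plus a pseudodifferential perturbation of order $-2$. The acoustic variables carry the weight $\jp{\partial_y/k}^{-1/2}$, which reflects the classical conservation of wave action. The vorticity variable is the corrected vorticity $\Theta$ of \cite{LZZ}.

\subsubsection{An energy estimate with absorption}
The shear moves transverse frequencies in one direction, so a monotone Fourier weight produces dissipation. This is the positive commutator method \cite{Mo,GNRS}. Our weights are adapted from the bounded and drifting weights of \cite{LZZ}. After a dilation, they absorb a perturbation of any size outside a bounded frequency interval. Inside that interval we add an artificial damping term, a device borrowed from scattering theory \cite{DV}.

\subsubsection{Removing the absorption}
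The low frequencies of the true solution satisfy a Volterra equation with a rapidly decaying kernel, as in linear Landau damping \cite{MV}. To solve it we need a single resolvent bound, in which any loss of derivatives is allowed. We obtain this bound from \eqref{S} by ODE methods. The lower bounds follow from a wave operator in the spirit of Kato \cite{K}.

\subsection{Outline of the paper}
Section \ref{s2} collects the pseudodifferential facts we use. Section \ref{s3} contains the normal form and the energy estimate. Section \ref{s4} studies the mode equation, and Section \ref{s5} proves Theorem \ref{criteria}. Theorems \ref{main} and \ref{sharp} are proved in Section \ref{s6}.

\subsection{Notations}
We write $\jp\eta=(1+\eta^2)^{1/2}$, $D=-i\partial_y$ and $\Lambda=\jp D$. An unlabelled norm is that of $L^2(\R_y)$. Implicit constants may depend on $U$ and $M$ unless stated otherwise. Solutions may be complex valued. We treat $k\ge1$, since negative $k$ follow by complex conjugation.

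\section{Preliminaries}\label{s2}

A \emph{weight} is a function $\varpi>0$ with $\varpi(\eta)\le C\jp{\eta-\xi}^N\varpi(\xi)$. Let $S(\varpi)$ be the class of symbols with $|\partial_y^j\partial_\eta^la(y,\eta)|\le C_{jl}\varpi(\eta)$, and let $\Psi^r=\op S(\jp\eta^r)$, in the left quantization. We use the following standard result \cite[Chapter 4]{Zw}.

\begin{theorem}
We have $\op S(\varpi_1)\op S(\varpi_2)\subset\op S(\varpi_1\varpi_2)$, and operators in $\op S(1)$ are bounded on $L^2$. The bounds depend only on finitely many seminorms and on the constants $C,N$ of the weights.
\end{theorem}

We apply the theorem finitely many times, with bounded $N$. This is what determines the integer $n$ in \eqref{H}.

\begin{lemma}\label{comm}
Let $\phi(y)$ have bounded derivatives of order $\ge1$, and let $f(\eta)$ be a Fourier multiplier. If $f'\in S(\varpi)$, then $[f(D),\phi]\in\op S(\varpi)$. If $f''\in S(\varpi)$, then $[f(D),\phi]+i\phi'f'(D)\in\op S(\varpi)$. The seminorms are bounded by multiples of $W^{j,\infty}$ norms of $\phi'$ and of $\phi''$, respectively.
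\end{lemma}

\begin{proof}
By Taylor's formula, the two symbols are the oscillatory integrals
\[
\frac{-i}{2\pi}\int_0^1\!\!\iint e^{-iz\lambda}f'(\eta+\vartheta\lambda)\phi'(y+z)\,d\lambda\,dz\,d\vartheta,\qquad
\frac{-1}{2\pi}\int_0^1(1-\vartheta)\!\iint e^{-iz\lambda}f''(\eta+\vartheta\lambda)\phi''(y+z)\,d\lambda\,dz\,d\vartheta .
\]
Integrate by parts in $z$ and $\lambda$, and use $\varpi(\eta+\vartheta\lambda)\lesssim\jp\lambda^N\varpi(\eta)$.
\end{proof}

\section{Reformulation and the basic energy estimate}\label{s3}

Fix $k\ge1$. Set $V(y)=kU(y/k)$, $\mu=M/k$ and $(p,u,w)(y)=(\rho_k/M,v_k)(y/k)$. With $\cD=\partial_t+iV$, system \eqref{lin} becomes
\begin{equation}\label{puw}
\cD p+\tfrac i\mu(u+Dw)=0,\qquad\cD u+V'w+\tfrac i\mu p=0,\qquad\cD w+\tfrac i\mu Dp=0 .
\end{equation}
Here $V'\in[U'_{\inf},U'_{\sup}]$ and $\|V''\|_{W^{n,\infty}}\lesssim1/k$. Put
\[
d=u+Dw,\qquad b=w-Du,\qquad r=b-i\mu V'p .
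\]
These are the rescaled $\alpha_k$, $\omega_k$, $q_k$, divided by $ik$. The Helmholtz decomposition reads
\begin{equation}\label{helm}
(u,w)=\Lambda^{-2}(d,Dd)+\Lambda^{-2}(-Db,b).
\end{equation}
Since $[D,\cD]=V'$, we find
\begin{equation}\label{pdr}
\cD p=-\tfrac i\mu d,\qquad\cD d=-2V'w-\tfrac i\mu\Lambda^2p,\qquad\cD r=-iV''w .
\end{equation}

\subsection{The normal form}

Let $\beta=V'D\Lambda^{-2}$ and define $Z=(R,A,\Theta)$ by
\[
R=\Lambda^{-1/2}p,\qquad A=\Lambda^{-3/2}d+\tfrac{i\mu}2\Lambda^{-1}\beta R,\qquad\Theta=r-\mu V''D\Lambda^{-2}p .
\]
The map $(p,d,r)\mapsto Z$ is triangular. With $\Gamma=iV'+V''D\Lambda^{-2}\in\Psi^0$ we have $b=\Theta+\mu\Gamma p$. Hence, uniformly in $k$ and for $|s|\le5$,
\begin{equation}\label{equiv}
\|Z\|_{H^s}\approx\|(p,u,w)\|_{H^{s-1/2}}+\|r\|_{H^s}.
\end{equation}
Up to the scaling factor $k^{1/2}$, the right side is the contribution of the mode $k$ to the $\cX^s$ norm.

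\begin{proposition}\label{nf}
System \eqref{puw} is equivalent to
\begin{equation}\label{Z}
\partial_tZ+iHZ=\cR Z,\qquad H=V+\frac{\Lambda}{\mu}\begin{pmatrix}0&1&0\\1&0&0\\0&0&0\end{pmatrix},
\end{equation}
where $\cR$ is a matrix in $\Psi^{-2}$, bounded uniformly in $k$. All its entries except $\cR_{23}$ are $O(1/k)$ in $\Psi^{-2}$.
\end{proposition}

\begin{proof}
Write $\mathcal O$ for any operator that is $O(1/k)$ in $\Psi^{-2}$, and recall $\mu=M/k$. Lemma \ref{comm} gives
\[
\cD\Lambda^sf=\Lambda^s\cD f+(-s\beta+\mathcal O)\Lambda^sf .
\]
Let $A_0=\Lambda^{-3/2}d$. The first equation in \eqref{pdr} yields $\cD R+\frac i\mu\Lambda A_0=\frac12\beta R+\mathcal OR$, that is,
\[
\cD R+\tfrac i\mu\Lambda A=\mathcal OR .
\]
In the second equation insert $w=\Lambda^{-2}(D\Lambda^{3/2}A_0+\Theta+\mu\Gamma\Lambda^{1/2}R)$. Since $\Lambda^{-3/2}V'D\Lambda^{-1/2}=\beta+\mathcal O$,
\[
\cD A_0+\tfrac i\mu\Lambda R=(\tfrac32-2)\beta A_0+\mathcal OA_0+\mathcal OR-2\Lambda^{-3/2}V'\Lambda^{-2}\Theta .
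\]
On the other hand, $[V,\Lambda^{-1}\beta]\in\Psi^{-3}$ and $\Lambda^{-1}\beta\Lambda=\beta+\mathcal O$, so
\[
\cD\big(\tfrac{i\mu}2\Lambda^{-1}\beta R\big)=\tfrac12\beta A+\mathcal OA+\mathcal OR .
\]
When we add the last two identities, the terms of order $-1$ cancel:
\[
\cD A+\tfrac i\mu\Lambda R=\mathcal OA+\mathcal OR-2\Lambda^{-3/2}V'\Lambda^{-2}\Theta .
\]
Finally, $d$ drops out of the equation for $\Theta$:
\[
\cD\Theta=-iV''\Lambda^{-2}\Theta-i\mu V''\big(\Lambda^{-2}\Gamma+[V,D\Lambda^{-2}]\big)\Lambda^{1/2}R .
\]
Modulo $\Psi^{-3}$, the operator in parentheses is $iV'\Lambda^{-2}+iV'(1-D^2)\Lambda^{-4}=2iV'\Lambda^{-4}$. It therefore lies in $\Psi^{-3}$, and $\cD\Theta=\mathcal O\Theta+\mathcal OR$.
\end{proof}

The operator $H$ is essentially self-adjoint on Schwartz functions. By Trotter's formula, $e^{-itH}$ is also a strongly continuous group on the Sobolev spaces we use. Since $\cR$ is bounded on them, the same is true of the flow $S(t)$ of \eqref{Z}. Energy identities below are computed for regular data and extended by density.

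\subsection{The energy estimate with absorption}

\begin{proposition}\label{absorb}
Let $\cR\in\Psi^{-2}$. There are $L\ge1$ and $N\ge0$ such that, with $\chi=\mathbf 1_{[-L,L]}(D)$, every solution of
\begin{equation}\label{damped}
\partial_tZ+iHZ=\cR Z-N\chi Z+\chi G
\end{equation}
satisfies, for $0\le s\le4$,
\begin{equation}\label{wen}
\sup_{t\ge0}\jp t^s\|Z(t)\|_{H^{-s}}+\|\jp t^s\chi Z\|_{L^2_tL^2_y}\lesssim\|Z(0)\|_{H^s}+\|\jp t^sG\|_{L^2_tL^2_y}.
\end{equation}
All constants depend only on the bounds for $V$ and the seminorms of $\cR$, and not on $\mu$. If $\cR$ is small enough in $\Psi^{-2}$, one can take $N=0$.
\end{proposition}

\begin{proof}
Let $a=U'_{\inf}/2$ and $g(x)=1+x+\jp x$. For $L\ge1$ define
\[
m(t,\eta)=e^{\arctan(\eta/L)}\,g\Big(\frac{\eta+at}L\Big)^s,\qquad h=(\partial_\eta\log m)^{1/2}.
\]
We have $g\approx\jp{x_+}$, $g'\approx\jp{x_-}^{-2}$ and $|g^{(j)}|\lesssim\jp x^{-3}\lesssim g'$ for $j\ge2$, where $x_\pm=\max(\pm x,0)$. Hence the following hold uniformly in $L$, $t$, $s$. The functions $m^{\pm1}$ and $h^{\pm1}$ are weights, each belongs to its own symbol class, and
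\[
\partial_\eta h\in L^{-1}S(h),\qquad\partial_\eta^2m\in L^{-1}S(mh^2),\qquad\partial_t\log m\le ah^2,\qquad h^2\ge\frac L{L^2+\eta^2}.
\]
Regard $m$ and $h$ as Fourier multipliers. Lemma \ref{comm} gives
\[
i[V,m]m^{-1}\in-hV'h+L^{-1}\op S(h^2).
\]
Also $m\cR m^{-1}\in\Psi^{-2}$ uniformly. The multiplier $m$ commutes with $\chi$ and with the acoustic part of $H$. So $Z_m=mZ$ satisfies
\[
\frac12\frac d{dt}\|Z_m\|^2\le-\Big(a-\frac{C_0}L\Big)\|hZ_m\|^2+C_1\|\Lambda^{-1}Z_m\|^2-N\|\chi Z_m\|^2+\|m\chi G\|\,\|\chi Z_m\|,
\]
with $C_0,C_1$ independent of $L$, and $C_1$ bounded by a seminorm of $\cR$.

Choose $L\ge\max(1,2C_0/a,8C_1/a)$ and $N=C_1$. Then $C_1\jp\eta^{-2}\le ah^2/4$ for $|\eta|\ge L$, while $C_1\jp\eta^{-2}\le N$ everywhere. Therefore
\begin{equation}\label{diss}
\frac12\frac d{dt}\|Z_m\|^2\le-\frac a4\|hZ_m\|^2+\|m\chi G\|\,\|\chi Z_m\| .
\end{equation}
If instead $L=\max(1,2C_0/a)$ and $C_1\le a/(4L)$, then \eqref{diss} holds with $N=0$, because $h^2\ge L^{-1}\jp\eta^{-2}$.

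With $L$ now fixed, we have $\|\chi Z_m\|\lesssim\|hZ_m\|$ and $\jp t^s\jp\eta^{-s}\lesssim m\lesssim\jp t^s\jp\eta^s$. Young's inequality and integration in time give \eqref{wen}.
\end{proof}

\section{Properties of the mode equation}\label{s4}

In this section and the next we use a different scaling. Given $k$ and $c$, let $U(y_c)=\re c$ and set
\begin{equation}\label{scale}
\ell=(k^2+kM)^{-1/2},\quad V(y)=\frac{U(y_c+\ell y)-U(y_c)}\ell,\quad\kappa=k\ell,\quad\nu=kM\ell^2,\quad\gamma=\frac{\im c}\ell .
\end{equation}
Then $\kappa^2+\nu=1$. Put $W=V-i\gamma$. For solutions of \eqref{lin} proportional to $e^{ik(x-ct)}$, the rescaled functions $P=\rho/M^2$, $Q=k^2\ell^3v_1$, $\psi=-ik\ell^2v_2$ satisfy
\begin{equation}\label{ode}
P'=W\psi,\qquad\psi'=-\nu^2WP-Q,\qquad WQ+V'\psi+\kappa^2P=0 .
\end{equation}
Eliminating $Q$ and $\psi$ gives \eqref{PB}. Condition \eqref{rad} becomes $\nu P\mp i\psi=o(|y|^{1/2})$ as $y\to\pm\infty$, and a solution with this property at one end is called \emph{outgoing} there. Differentiating the last equation in \eqref{ode} gives
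\begin{equation}\label{vort}
Q'+\kappa^2\psi=\nu^2V'P-V''\psi/W .
\end{equation}
The left side is a constant multiple of the vorticity. For $\nu=0$, \eqref{ode} reduces to Rayleigh's equation for $\psi$.

We study \eqref{ode} for parameters with $V(0)=0$, $V'\in[U'_{\inf},U'_{\sup}]$, $\kappa,\nu\in[0,1]$, and with $V''$, $V'''$, $\gamma\ge0$ bounded by a fixed constant. Convergence of $V$ is understood in $C^3_{\rm loc}$.

\subsection{The critical layer and the far field}

\begin{lemma}\label{crit}
Take $\arg W\in[-\pi,0]$ and let $\mathbf x=(P,\,Q-\kappa^2V''(V')^{-2}P\log W)$. For $\gamma>0$, system \eqref{ode} is equivalent to $\mathbf x'=\mathbf M\mathbf x$, where the matrix $\mathbf M$ extends to $\gamma=0$ and depends continuously in $L^1_{\rm loc}$ on all parameters. Moreover, $\mathbf M|_\gamma-\mathbf M|_{\gamma=0}=O(\gamma^{3/4})$ in $L^1_{\rm loc}$.
\end{lemma}

\begin{proof}
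Substitute $\psi=-(WQ+\kappa^2P)/V'$ into $P'=W\psi$ and \eqref{vort}. The only singular term is $\kappa^2V''P/(V'W)$, and it is cancelled by the derivative of the logarithm. So $\mathbf M$ is a quadratic polynomial in $\log W$ whose coefficients are locally bounded and smooth in $\gamma$. The claims follow from $|V|\approx|y|$ and $|\log W-\log(V-i0)|\lesssim\log(1+\gamma/|y|)$.
\end{proof}

For $\gamma=0$, the solutions of $\mathbf x'=\mathbf M\mathbf x$ are thus exactly the admissible solutions of \eqref{PB}.

Now let $\nu>0$ and put $p=\nu P$, $w=i\psi$, $\Omega=\nu W$. For $y\ne0$,
\begin{equation}\label{pw}
p'=-i\Omega w,\qquad w'=-i\Omega p+(\Omega'w+i\kappa^2p)/\Omega .
\end{equation}
Let $\varphi=\Omega-\kappa^2/(2\Omega)$ and $Y=C_*\nu^{-2}$, with $C_*$ large. For $y\ge Y$ we have $-2\nu\gamma\le\im\varphi\le-\nu\gamma$. The next lemma is a uniform version of Levinson's theorem \cite{Le}.

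\begin{lemma}\label{jost}
The solutions that are outgoing at $+\infty$ are the multiples of one solution $X^+$. On $[Y,\infty)$ it satisfies
\begin{equation}\label{wkb}
|p-w|\le\tfrac14|p+w|,\qquad|p|\approx|w|\approx|\Omega|^{1/2}\exp\int_Y^y\im\varphi .
\end{equation}
If $\gamma>0$, every solution independent of $X^+$ grows exponentially. The corresponding vector $\mathbf x^+$ depends continuously on the parameters for $\nu>0$, locally uniformly in $y$. In the same sense, $\mathbf x^+|_\gamma-\mathbf x^+|_{\gamma=0}=O(\gamma^{3/4})$ for fixed $\nu$.

For fixed $\nu$, if a source $f$ is added to \eqref{pw}, there is a solution on $[Y,\infty)$ with $|p|+|w|\lesssim y^{1/2}\|y^{-1/2}f\|_{L^1(Y,\infty)}$. The analogous statements hold at $-\infty$, with a solution $X^-$.
\end{lemma}

\begin{proof}
The functions $b_\pm=\Omega^{-1/2}(p\pm w)$ satisfy
\[
b_\pm'=\mp i\varphi b_\pm+e_\pm b_\mp,\qquad e_\pm=\frac{\pm i\kappa^2-\Omega'}{2\Omega}.
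\]
Put $a_\pm=b_\pm\pm\frac{ie_\pm}{2\varphi}b_\mp$ and $\mathbf a=(a_+,a_-)$. Since $|\Omega|\gtrsim\nu y$ and $|\Omega'|+|\Omega''|\lesssim\nu$, we obtain on $[Y,\infty)$
\[
a_\pm'=\mp i\varphi a_\pm+(\cE\mathbf a)_\pm,\qquad|\cE|\lesssim\nu|\Omega|^{-2}+|\Omega|^{-3}\lesssim\nu^{-1}y^{-2}.
\]
Thus $\|\cE\|_{L^1(Y,\infty)}\lesssim1/C_*$. For $y_1\le y_2$ let $I(y_1,y_2)=\exp(-i\int_{y_1}^{y_2}\varphi)$, so that $|I|\le1$. Define $X^+$ by $\mathbf a=I(Y,y)\widetilde{\mathbf a}$, where
\[
\widetilde a_+=1-\int_y^\infty(\cE\widetilde{\mathbf a})_+\,dy',\qquad\widetilde a_-=-\int_y^\infty I(y,y')^2(\cE\widetilde{\mathbf a})_-\,dy' .
\]
This is a contraction in $L^\infty$. Its solution stays close to $(1,0)$ and tends to $(1,0)$ at infinity, which gives \eqref{wkb} and the outgoing property.

A second solution is $\mathbf a=I(Y,y)^{-1}\widehat{\mathbf a}$, where
\[
\widehat a_+=\int_Y^yI(y',y)^2(\cE\widehat{\mathbf a})_+\,dy',\qquad\widehat a_-=1-\int_y^\infty(\cE\widehat{\mathbf a})_-\,dy' .
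\]
Here $\widehat a_-\to1$. So this solution is not outgoing, and it grows exponentially when $\gamma>0$.

Continuity in the parameters follows from dominated convergence and Lemma \ref{crit}. For fixed $\nu$ we have $|\partial_\gamma\cE|\lesssim y^{-2}$, and $I(y,y')^2$ differs from its value at $\gamma=0$ by $O((\gamma y')^{3/4})$. This gives the H\"older bound.

With a source, solve by contraction in $L^\infty$, integrating the equation for $a_+$ from $Y$ and the equation for $a_-$ from $\infty$. The symmetry $(W,P,\psi)(y)\mapsto(-\overline W,\overline P,\overline\psi)(-y)$ exchanges the two ends.
\end{proof}

Define $E=\det(\mathbf x^+(0),\mathbf x^-(0))$. This function is continuous in the parameters for $\nu>0$, and it vanishes exactly when there is a mode.

The reduction of uniform shear to Weber's equation is classical; see, for example, \cite{NGG}. It gives the following.

\begin{lemma}\label{couette}
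If $V=ay$ with $a>0$, and $\nu>0$, $\kappa\ge0$, $\gamma\ge0$, then there is no mode.
\end{lemma}

\begin{proof}
From \eqref{ode} and \eqref{vort},
\[
Q''=(\kappa^2-\nu^2W^2)Q,\qquad Q'\pm i\nu WQ=(\nu a\mp i\kappa^2)(\nu P\mp i\psi).
\]
In particular $Q$ determines $P$ and $\psi$. With $z=e^{i\pi/4}(2\nu/a)^{1/2}W$ and $\lambda=\kappa^2/(2i\nu a)$, the equation is $Q_{zz}=(z^2/4+\lambda)Q$. It has an entire solution $\mathsf U_\lambda(z)\sim z^{-\lambda-1/2}e^{-z^2/4}$ in $|\arg z|<3\pi/4$, and this expansion may be differentiated \cite[\S12.9]{NIST}. Hence $\mathsf U_\lambda(z)$ is outgoing as $y\to+\infty$, and $\mathsf U_{-\lambda}(iz)$ is outgoing as $y\to-\infty$. Along the ray $z>0$ the first decays and the second grows, so they are independent.
\end{proof}

\subsection{The resolvent estimate}

Let $\mathcal L_k$ be the generator of \eqref{lin} on the $k$-th mode, acting on $X=(\rho_k,v_k)$.

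\begin{proposition}\label{res}
Fix $k\ge1$ and $\delta>0$. Suppose that no profile in $\cH(U)$ has a mode with wave number $k$ and $k\im c\le2\delta$. If $0<\re z\le2\delta$, $X\in H^{-1}$ and $(z-\mathcal L_k)X=F\in H^3$, then
\[
\|X\|_{H^{-2}}\le C\|F\|_{H^3},
\]
with $C$ independent of $z$.
\end{proposition}

\begin{proof}
Write $z=-ikc$ and rescale by \eqref{scale}, so that $X=(P,Q,\psi)$. The parameters lie in a compact set on which $E\ne0$, so $|E|\gtrsim1$. After multiplying the components of $F$ by constants, the equation is $(W+\mathcal B)X=F$, where $\mathcal B$ is a first-order differential operator with bounded coefficients.

\medskip\noindent\textbf{Step 1. Localizing the source.}
Let $\sigma=(W-i)^{-1}$. This function and its derivatives are $O(\jp y^{-1})$. With $\mathcal C=-\sigma(\mathcal B+i)$ we have $X=\sigma F+\mathcal CX$. The function $X_1=X-\sigma F$, whose components we now call $(P,Q,\psi)$, satisfies
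\begin{equation}\label{inh}
\nu^2WP+Q+\psi'=f_1,\qquad WQ+V'\psi+\kappa^2P=f_2,\qquad W\psi-P'=f_3,
\end{equation}
with $\|\jp yf_j\|_{H^2}\lesssim\|F\|_{H^3}$.

\medskip\noindent\textbf{Step 2. The far field.}
By \eqref{inh}, the derivative of $\jp y^{-1}(P,\psi)$ lies in $H^{-1}$. So $\jp y^{-1}(P,\psi)\in L^2$, which excludes exponential growth. Eliminating $Q$ gives \eqref{pw} with a source. By Lemma \ref{jost}, there are constants $\lambda_\pm$ such that
\[
(P,\psi)=\lambda_\pm(P^\pm,\psi^\pm)+O(|y|^{1/2}\|F\|_{H^3})\qquad\text{for }\pm y\ge Y,
\]
where $P^\pm,\psi^\pm$ are the components of $X^\pm$.

\medskip\noindent\textbf{Step 3. Matching.}
Differentiate the middle equation of \eqref{inh}. Compared with Lemma \ref{crit}, the equation for $Q'$ has one additional singular term $f_4/W$, where
\[
f_4=f_2'-V'f_1+\kappa^2f_3-V''f_2/V'\in H^1 .
\]
Subtract $(f_4/V')\log W$ from the second component of $\mathbf x$. Then $\mathbf x'=\mathbf M\mathbf x+\mathbf f$ with $\|\mathbf f\|_{L^1(-Y,Y)}\lesssim\|F\|_{H^3}$. Gronwall's inequality gives
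\[
\lambda_+\mathbf x^+(0)-\lambda_-\mathbf x^-(0)=O(\|F\|_{H^3}).
\]
Since $|E|\gtrsim1$, we get $|\lambda_\pm|\lesssim\|F\|_{H^3}$. Hence $\|\jp y^{-2}X\|\lesssim\|F\|_{H^3}$.

Finally, $X=\sigma F+\mathcal C\sigma F+\mathcal C^2X$ and $\|\mathcal C^2X\|_{H^{-2}}\lesssim\|\jp y^{-2}X\|$.
\end{proof}

\section{Verification and failure of the spectral condition}\label{s5}

Away from $W=0$, the displacement $\xi=\psi/W$ turns \eqref{ode} into
\begin{equation}\label{disp}
P'=W^2\xi,\qquad\xi'=(\kappa^2W^{-2}-\nu^2)P .
\end{equation}
Writing $P\overline\xi=\cG+i\cF$, we obtain
\begin{equation}\label{flux}
\cG'=\re(W^2)|\xi|^2+\big(\kappa^2\re W^{-2}-\nu^2\big)|P|^2,\qquad
\cF'=2\im W\re W\big(|\xi|^2+\kappa^2|P|^2|W|^{-4}\big).
\end{equation}

\subsection{Limits of modes}

\begin{lemma}\label{closed}
Suppose that $(V_j,\gamma_j,\kappa_j,\nu_j)$ has a mode, where $\kappa_j^2+\nu_j=1$ and $0<\nu_j\to\nu_\infty$. Suppose that $V_j\to V_\infty$, with the uniform bounds on the profiles required in Section \ref{s4}. Then $\gamma_j$ is bounded. If $\nu_\infty>0$, then $V_\infty$ has a mode. If $\nu_\infty=0$, then Rayleigh's equation for $V_\infty$ with wave number $1$ has a nonzero $L^2$ solution for some $c=i\gamma$, $\gamma\ge0$.
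\end{lemma}

\begin{proof}
We drop the index $j$. Constants in this proof are independent of $j$.

\medskip\noindent\textbf{Step 1. The bound on $\gamma$.}
If $\gamma>0$, integrating $(\im P\overline\psi)'$ over $\R$ gives
\[
\gamma\int\big(|\psi|^2+\nu^2|P|^2+\kappa^2|P/W|^2\big)\le U'_{\sup}\int|\psi||P/W| .
\]
Since $|W|\ge\gamma$, we get $2\gamma(\kappa^2+\nu^2\gamma^2)^{1/2}\le U'_{\sup}$. So $\gamma$ is bounded, and we may assume that it converges. If $\nu_\infty>0$, the continuity of $E$ finishes the proof.

From now on let $\nu\to0$, and normalize $|\mathbf x(0)|=1$. By Lemma \ref{crit}, a subsequence converges locally uniformly to a nonzero solution of \eqref{ode} with $\nu=0$ and $\kappa=1$. Its component $\psi$ is not identically zero. We show that $\psi\in L^2$ near $+\infty$; the other end is symmetric.

\medskip\noindent\textbf{Step 2. A polynomial bound at the sonic point.}
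We have $\cF=\re(p\overline w/\overline\Omega)$, and $|\Omega(Y)|\approx\nu^{-1}$. So \eqref{wkb} gives
\[
\cF(Y)\gtrsim\nu(|p|^2+|w|^2)(Y).
\]
By \eqref{flux}, $\cF$ is positive and non-increasing on $(0,Y]$. Define $y_3<y_2<y_1$ as the points where $\nu V$ equals $\frac12$, $1-\nu$ and $1$. On $[y_1,Y]$ consider
\[
e=|w|^2+\big(1-\kappa^2(\nu V)^{-2}\big)|p|^2 .
\]
If $\gamma=0$, then \eqref{pw} gives $e'=2\Omega'(|w|^2/\Omega+\kappa^2|p|^2/\Omega^3)\ge0$. In general the coefficients of \eqref{pw} differ from those at $\gamma=0$ by $O(\nu\gamma)$, so $e'\ge-C\nu\gamma(|p|^2+|w|^2)$. Since $\nu^{-1}\le V\lesssim\nu^{-2}$ on this interval, \eqref{flux} gives $-\cF'\gtrsim\gamma\nu^4(|p|^2+|w|^2)$. Thus $e'\ge C\nu^{-3}\cF'$, and
\[
(|w|^2+\nu|p|^2)(y_1)=e(y_1)\lesssim\nu^{-3}\cF(y_1).
\]
The interval $[y_2,y_1]$ has bounded length, and \eqref{pw} has bounded coefficients there. Hence for $0<y_0\le y_2$,
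\begin{equation}\label{poly}
\cG(y_2)\lesssim\nu^{-4}\cF(y_0)\le\nu^{-4}|P\xi|(y_0).
\end{equation}

\medskip\noindent\textbf{Step 3. The subsonic region.}
Fix $y_*$ large, independently of $j$. For small $\nu$, \eqref{flux} gives $\cG'\ge0$ on $[y_3,y_2]$, and
\[
\cG'\ge\tfrac12\big(|\psi|^2+|P/W|^2\big)\ge|\cG|\qquad\text{on }[y_*,y_3].
\]
If $y_0\ge y_*$ is fixed and $\cG(y_0)>0$, then $\cG(y_2)\ge e^{y_3-y_0}\cG(y_0)$, where $y_3\gtrsim1/\nu$. Comparison with \eqref{poly} shows that the limit solution has $\cG\le0$ on $[y_*,\infty)$. Therefore it satisfies $\int_{y_*}^\infty|\psi|^2\le-2\cG(y_*)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criteria}(a), (b)]
Suppose (a) fails along a sequence $\epsilon_0\to0$, and rescale the modes by \eqref{scale}. Since $\ell\le(1+M)^{-1/2}$, we have $V_j''\to0$ and $V_j'''\to0$ uniformly. So a subsequence converges to a Couette flow. If $\nu_\infty>0$, Lemma \ref{closed} contradicts Lemma \ref{couette}. If $\nu_\infty=0$, it produces a nonzero $L^2$ solution of $\psi''=\psi$, which is impossible.

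Suppose (b) fails along a sequence $M_j\to0$. Then $\nu_j=M_j/(k_j+M_j)\to0$. If $k_j\to\infty$ along a subsequence, the limit profile is a Couette flow, and we conclude as before. Otherwise we may take $k_j=k$ constant. Then $\ell_j\to1/k$, and the limit is a rescaled element of $\cH(U)$. Lemma \ref{closed} now contradicts the hypothesis.
\end{proof}

\subsection{Unstable profiles}

\begin{proof}[Proof of Theorem \ref{criteria}(c)]
We take $\nu=1$ and $W=V-c$ in \eqref{disp}.

\medskip\noindent\textbf{Step 1. Smoothing a step profile.}
Let $\Phi$ be a non-decreasing step function with jumps in $(-y_*,y_*)$, and let $\kappa_0\in[0,1]$. Suppose that \eqref{disp}, with $V=\Phi$ and $\kappa=\kappa_0$, has a nonzero continuous decaying solution at an isolated value $c_0$, where $\im c_0>0$ and $\Phi(-\infty)<\re c_0<\Phi(\infty)$. Let $V_\epsilon$ be $\epsilon y$ plus a mollification of $\Phi$ at scale $\epsilon$. This profile satisfies \eqref{H}. We claim that it has an unstable mode whenever $\epsilon$ and $|\kappa-\kappa_0|$ are small.

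Let $c$ range over a small disc around $c_0$. The construction in Lemma \ref{jost} gives a solution for $V_\epsilon$ that decays at $+\infty$ and is holomorphic in $c$. By \eqref{flux} it satisfies
\[
\int_{y_*}^\infty|\xi|^2\lesssim|P\xi|(y_*),
\]
uniformly in $\epsilon$, $\kappa$, $c$. In particular $\xi(y_*)\ne0$.

Normalize $|(P,\xi)(y_*)|=1$ and let $(\epsilon,\kappa)\to(0,\kappa_0)$. Any limit solves the constant-coefficient system for $\Phi$ on $(y_*,\infty)$ and has $\xi\in L^2$. The exponents $\pm(\kappa_0^2-W^2)^{1/2}$ of that system have nonzero real part, so the limit is its decaying exponential. Thus $(P/\xi)(y_*)$ converges locally uniformly in $c$. The same holds at $-y_*$, and the transfer matrix across $[-y_*,y_*]$ also converges. Hurwitz's theorem proves the claim.

\medskip\noindent\textbf{Step 2. Any Mach number.}
Take the subsonic vortex sheet $\Phi=\frac12\operatorname{sgn}y$ and $\kappa_0=1$; compare \cite{Mi}. With $W_\pm=\pm\frac12-c$, the matching condition is
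\[
(1-W_+^2)^{1/2}W_+^{-2}+(1-W_-^2)^{1/2}W_-^{-2}=0 .
\]
For $c=i\gamma$ the left side is real. It is positive for small $\gamma$ and negative for large $\gamma$. So there is a root with $\gamma>0$, and it is isolated by analyticity. Then $U=V_\epsilon/M$ has an unstable mode with $k=1$.

\medskip\noindent\textbf{Step 3. Large Mach numbers.}
Take $\kappa_0=0$, so that \eqref{disp} becomes $\xi''+W^2\xi=0$. Let $\Phi$ equal $-1$, $1$, $1+\tau$ on $(-\infty,0)$, $(0,l)$, $(l,\infty)$, where $l=3\pi/4$ and $\tau>0$. The solution decaying at $-\infty$ is proportional to $e^{-i(1-c)y}-ce^{i(1-c)y}$ on $(0,l)$. It decays at $+\infty$ exactly when $\xi'(l)+i(1+\tau-c)\xi(l)=0$, that is, when
\[
c\,(2+\tau-2c)\,e^{2i(1-c)l}=\tau .
\]
For small $\tau$ there is a simple root $c=i\tau/2+O(\tau^2)$. By Step 1, a fixed $V=V_\epsilon$ has an unstable mode for $\nu=1$ and all small $\kappa$.

For $U(y)=M^{-1/2}V(M^{1/2}y)$ and $k=1$, rescaling by the length $M^{-1/2}$ gives exactly this problem, with $\kappa=M^{-1/2}$. These profiles have fixed bounds on $U'$, while $\|U''\|_{L^\infty}\approx M^{1/2}$ and $\|U'''\|_{L^\infty}\approx M$.
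\end{proof}

\section{Proof of the main theorem}\label{s6}

We return to the notation of Section \ref{s3}. The key estimate is
\begin{equation}\label{key}
\|Z(t)\|_{H^{-s}}\lesssim\jp t^{-s}\|Z(0)\|_{H^s},\qquad t\ge0,\quad0\le s\le2 .
\end{equation}

\subsection{Propagator estimates}

Large wave numbers need no spectral assumption. Replace $\Theta$ by $\lambda\Theta$ with $\lambda\ge1$. This leaves $H$ unchanged, and by Proposition \ref{nf} it makes $\cR=O(\lambda^{-1}+\lambda/k)$ in $\Psi^{-2}$. Fix $\lambda$ large and then $k_0$ large. Proposition \ref{absorb} with $N=0$ gives \eqref{key} uniformly for $k\ge k_0$. The remaining wave numbers are covered by the next result.

\begin{proposition}\label{low}
Let $k$ and $\delta$ be as in Proposition \ref{res}, and let $\chi$ be as in Proposition \ref{absorb}. Then \eqref{key} holds for every solution of \eqref{Z} with $\|\chi Z(t)\|=O(e^{\delta t})$.
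\end{proposition}

\begin{proof}
Let $T(t)$ be the flow of \eqref{damped} with $G=0$, and put $g=\chi Z$. Since $Z$ solves \eqref{damped} with $G=Ng$, it suffices by \eqref{wen} to prove
\begin{equation}\label{goal}
\|\jp t^sg\|_{L^2_tL^2_y}\lesssim\|Z(0)\|_{H^s}.
\end{equation}
Duhamel's formula gives the following equation in $\chi L^2$:
\[
g(t)=g_0(t)+\int_0^tK(t-t')g(t')\,dt',\qquad g_0=\chi T(t)Z(0),\quad K(t)=N\chi T(t)\chi .
\]
By \eqref{wen}, $g_0$ satisfies \eqref{goal} and $\|K(t)\|\lesssim\jp t^{-4}$. So the Laplace transform
\[
\widehat K(z)=N\chi(z+iH-\cR+N\chi)^{-1}\chi
\]
is holomorphic for $\re z>0$, and has two bounded continuous derivatives up to $\re z=0$.

\medskip\noindent\textbf{Step 1. Inverting $1-\widehat K$.}
Let $0<\re z\le2\delta$ and $f\in\chi L^2$, and set $Z_f=N(z+iH-\cR+N\chi)^{-1}f$. Then $\chi Z_f=\widehat K(z)f$ and
\[
(z+iH-\cR)Z_f=N(1-\widehat K(z))f .
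\]
Return to the variables $(\rho_k,v_k)$. By \eqref{equiv}, the solution lies in $H^{-1/2}$. The source has bounded frequency in the $Z$ variables, so Proposition \ref{res} applies and gives $\|\chi Z_f\|\lesssim\|(1-\widehat K(z))f\|$. Therefore
\[
\|f\|\lesssim\|(1-\widehat K(z))f\|\qquad\text{uniformly in }z .
\]
Next, $Z_f$ and $HZ_f$ lie in $L^2$, so $VZ_f\in H^{-1}$. Thus $f\mapsto\Lambda^{-1}Z_f$ is bounded into $H^1\cap\jp y^{-1}L^2$, and $\widehat K(z)$ is compact. By the Fredholm alternative and continuity, $(1-\widehat K)^{-1}$ exists and is uniformly bounded on $0\le\re z\le2\delta$.

\medskip\noindent\textbf{Step 2. Solving the Volterra equation.}
The transform $\widehat g$ is holomorphic for $\re z>\delta$, where it satisfies $(1-\widehat K)\widehat g=\widehat g_0$. By Step 1 it extends to $\re z>0$, with uniformly bounded $L^2$ norms on vertical lines. The Paley--Wiener theorem gives $g\in L^2_tL^2_y$, and
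\[
\widehat g(i\tau)=(1-\widehat K(i\tau))^{-1}\widehat g_0(i\tau),\qquad\tau\in\R .
\]
The operator-valued function $(1-\widehat K(i\tau))^{-1}$ is bounded with two bounded derivatives. So multiplication by it is bounded on $H^s(\R_\tau;L^2)$ for $s=0$ and $s=2$, and by interpolation for $0\le s\le2$. This is \eqref{goal}.
\end{proof}

\subsection{Growth and damping}

\begin{proof}[Proof of Theorem \ref{main}(i), (iii)]
Under \eqref{S}, apply Proposition \ref{low} for each $k<k_0$, with $\delta>\|\cR\|_{L^2\to L^2}$. Its growth hypothesis then holds for all solutions.

In case (iii), $E$ does not vanish at $\gamma=0$. Since $E$ is continuous and $\cH(U)$ is compact, the hypothesis of Proposition \ref{res} holds for some small $\delta$ and all $k<k_0$. Also $\|\chi Z\|\lesssim\|(p,u,w)\|$, so Proposition \ref{low} applies to the solutions in (iii).

In both cases \eqref{key} holds uniformly in $k$, and \eqref{e0} follows from \eqref{equiv}.

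Since $b=\Theta+\mu\Gamma\Lambda^{1/2}R$, we have $\|b\|_{H^{-s-1/2}}\lesssim\|Z\|_{H^{-s}}$. By \eqref{helm}, the two components of $v_{\rm sol}$ are bounded by $\|b\|_{H^{-1}}$ and $\|b\|_{H^{-2}}$. So \eqref{e2} and \eqref{e3} follow from \eqref{key} with $s=\frac12$ and $s=\frac32$.

For \eqref{e1}, use the physical energy identity for \eqref{puw}:
\[
\|(p,u,w)(t)\|^2=\|(p,u,w)(0)\|^2-2\int_0^t\re\jp{V'w,u}\,dt' .
\]
Here $\|w\|_{H^{-1/2}}\lesssim\|Z\|$ and $\|u\|_{H^{1/2}}\le\|d\|_{H^{-3/2}}+\|b\|_{H^{-1/2}}\lesssim\|Z\|$. So the integrand is $O(\|Z(0)\|^2)$, and summing over $k$ gives \eqref{e1}.

It remains to prove that the indices are optimal under \eqref{S}. Fix $k$. The symmetry $(p,u,w)(t)\mapsto(\overline p,\overline u,-\overline w)(-t)$ preserves \eqref{puw} and $|r|$, and it preserves the norms on the right of \eqref{equiv}. Hence \eqref{key} holds for negative times too. By Lemma \ref{comm},
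\[
\Big|\frac d{dt}\|Z\|^2_{H^2}\Big|\lesssim\|Z\|^2_{H^{3/2}}\lesssim\|Z\|_{H^2}^{3/2}\|Z(0)\|^{1/2}.
\]
Integration, followed by interpolation with the $L^2$ bound, gives
\begin{equation}\label{grow}
\|S(t)\|_{H^s\to H^s}\lesssim\jp t^s,\qquad t\in\R,\quad0\le s\le2 .
\end{equation}
Take $f\in H^2$ for which $v_{\rm sol}\ne0$; then both of its components are nonzero. If \eqref{e2} or \eqref{e3} held with a smaller index $s\ge0$, applying it at time $t$ to the datum $S(-t)f$ would give $1\lesssim t^{s-1/2}$ or $1\lesssim t^{s-3/2}$. This is false for large $t$.
\end{proof}

\subsection{Necessity of the spectral condition}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Suppose that an element of $\cH(U)$ has a mode. Rescale by \eqref{scale}, and call the parameters $V$ and $\gamma_0$. Then $V$ is a limit of rescaled translates $V_j$ of $U$, for which the assumed bound holds with one and the same constant. Multiply $X^-$ by a fixed number so that $X^-=X^+$ at $(V,\gamma_0)$.

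Let $\vartheta$ be smooth, equal to $0$ for $y\le1$ and to $1$ for $y\ge2$. For the parameters $(V_j,\gamma)$, with $\gamma>0$ bounded, put $X=\vartheta X^++(1-\vartheta)X^-$. This function and its first five derivatives decay exponentially. It solves $(z-\mathcal L_k)X=F$, where $\re z\approx\gamma$, $F$ is supported in $[1,2]$, and
\[
\|F\|_{H^5}\lesssim\Delta:=|\mathbf x^+(1)-\mathbf x^-(1)| .
\]
Integrate the identity $\frac d{dt}\big(e^{-zt}e^{t\mathcal L_k}X\big)=-e^{-zt}e^{t\mathcal L_k}F$ over $t>0$, and apply the assumed bound to the data $X$ and $F$. Either component of $v_{\rm sol}$ controls $\|\partial_y\omega\|_{H^{-3}}$. So the density or the vorticity of $X$ satisfies
\begin{equation}\label{quasi}
\|\rho\|\lesssim\gamma^{-3/2}\Delta\qquad\text{or}\qquad\|\partial_y\omega\|_{H^{-3}}\lesssim\gamma^{-1/2}\Delta ,
\end{equation}
according as the growth bound or a damping bound is assumed. Letting $j\to\infty$, we obtain \eqref{quasi} for $V$ itself.

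By \eqref{vort} and \eqref{wkb}, the mode has $|\omega|\approx|\rho|$ for large $y$. Hence its vorticity is not constant on $(Y,\infty)$. If $\gamma_0>0$, take $\gamma=\gamma_0$. Then $\Delta=0$, and both alternatives in \eqref{quasi} are impossible.

If $\gamma_0=0$, let $\gamma\to0$. By Lemma \ref{jost}, $\Delta\lesssim\gamma^{3/4}$. The second alternative then forces the mode to have $\partial_y\omega=0$ on $(Y,\infty)$, which is false. The first gives $\|\rho\|\lesssim\gamma^{-3/4}$, whereas \eqref{wkb} gives
\[
\|\rho\|^2\gtrsim\int_Y^\infty ye^{-4\nu\gamma y}\,dy\gtrsim\gamma^{-2}.
\]
This is again a contradiction.
\end{proof}

\subsection{Scattering and lower bounds}

\begin{proof}[Proof of Theorem \ref{sharp}]
The upper bounds are in Theorem \ref{main}. For the lower bounds it suffices to consider one mode $k$.

\medskip\noindent\textbf{Step 1. The wave operator.}
The free flow $e^{-itH}$ satisfies \eqref{key}, by Proposition \ref{absorb} with $\cR=0$. For $f\in H^2$, the time derivatives of $e^{itH}S(t)f$ and $S(-t)e^{-itH}f$ are therefore $O(\jp t^{-2})$ in $L^2$. Both families of operators are uniformly bounded on $L^2$. So they converge strongly as $t\to\infty$, and their limits are inverse to each other. Thus
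\[
Z(t)=e^{-itH}Z_\infty+o(1)\quad\text{in }L^2,
\]
and $Z(0)\mapsto Z_\infty=(R_\infty,A_\infty,\Theta_\infty)$ is an isomorphism of $L^2$.

Let $\mathcal Y$ be the set of data in $\cX^{3/2}$ with $R_\infty=A_\infty=0$ for every $k$. It is a closed subspace. It has infinite codimension, because the image of $H^{3/2}$ under $Z(0)\mapsto(R_\infty,A_\infty)$ is dense. From now on, fix a mode with $(R_\infty,A_\infty)\ne0$.

\medskip\noindent\textbf{Step 2. Equipartition.}
Under the free flow, $\zeta_\pm=R\pm A$ evolves by $H_\pm=V\pm\Lambda/\mu$. For Schwartz data,
\[
\tfrac2\mu\jp{\zeta_+,\zeta_-}=\jp{H_+\zeta_+,\Lambda^{-1}\zeta_-}-\jp{\Lambda^{-1}\zeta_+,H_-\zeta_-}-\jp{[\Lambda^{-1},V]\zeta_+,\zeta_-}.
\]
The norms $\|H_\pm\zeta_\pm\|$ are conserved, and $\|\Lambda^{-1}\zeta_\pm\|\to0$. So $\jp{\zeta_+,\zeta_-}\to0$, and by density this holds for all $L^2$ data. Since $\|R\|^2-\|A\|^2=\re\jp{\zeta_+,\zeta_-}$, Step 1 shows that for the true solution both $\|R(t)\|^2$ and $\|A(t)\|^2$ tend to $\frac12\|(R_\infty,A_\infty)\|^2>0$.

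\medskip\noindent\textbf{Step 3. The rates.}
Combine $\|R\|^2\le\|R\|_{H^s}\|R\|_{H^{-s}}$, and the same inequality for $A$, with \eqref{key} and \eqref{grow}. For large $t$,
\[
\|R\|_{H^{1/2}}\gtrsim t^{1/2},\qquad\|A\|_{H^{1/2}}\gtrsim t^{1/2},\qquad\|R\|_{H^{-s}}\gtrsim t^{-s}\quad(s=\tfrac12,\tfrac32).
\]
Since $\|p\|=\|R\|_{H^{1/2}}$ and $\|\Lambda^{-1}d\|\ge\|A\|_{H^{1/2}}-C\|R\|$, this gives the lower bounds for $\rho$ and $v_{\rm irr}$.

Next, $b=r+i\mu V'p$, and multiplication by $V'$ is an isomorphism of $H^{-s-1/2}$. Hence
\[
\|R\|_{H^{-s}}\lesssim\|b\|_{H^{-s-1/2}}+\|Z\|_{H^{-s-1/2}},\qquad s=\tfrac12,\tfrac32 .
\]
The last term is $O(t^{-s-1/2})$ for data in $H^{s+1/2}$, and $O(t^{-s})$ for data in $H^s$. By density it is $o(t^{-s})$ for data in $H^s$. Thus $\|b\|_{H^{-1}}\gtrsim t^{-1/2}$ and $\|b\|_{H^{-2}}\gtrsim t^{-3/2}$. By \eqref{helm}, these are lower bounds for $\|v_{\rm sol}\|$ and $\|(v_{\rm sol})_2\|$. Since $\|(v_{\rm sol})_2\|\lesssim t^{-3/2}$, the first of them also holds for $\|(v_{\rm sol})_1\|$.
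\end{proof}

\end{document}
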